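# Fully Dynamic Exact Minimum Cut in Subpolynomial Amortized Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain the exact edge connectivity of an unweighted $n$-vertex multigraph under edge insertions and deletions in $2^{O(\log^{3/4}n)}=n^{o(1)}$ amortized time per update, for all values of the connectivity. The best previous bounds were $\tilde O(n^{12/13})$ for simple graphs and $\tilde O(n^{3/2})$ for multigraphs. The algorithm is randomized, also maintains a minimum cut, and works against an adaptive adversary. As a consequence, the maximal $k$-edge-connected subgraphs of an unweighted graph can be found in almost-linear time for every $k$.

## 1. Introduction

Let $\lambda(G)$ be the number of edges in a minimum cut of $G$. The following bounds were known for maintaining $\lambda(G)$ exactly under edge insertions and deletions.

| Source | Update time | Restriction |
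|---|---|---|
| de Vos, Christiansen [dVC25], improving Thorup [Tho07] | $\tilde O(\sqrt n\,\lambda_{\max}^{5.5})$ | $\lambda\le\lambda_{\max}$ |
| Jin, Sun, Thorup [JST24] | $n^{o(1)}$ | $\lambda\le(\log n)^{o(1)}$ |
| El-Hayek, Henzinger, Li [EHL26] | $n^{o(1)}$ amortized | $\lambda\le 2^{O(\log^{3/4-\epsilon}n)}$ |
| Goranci et al. [GHN+23] | $\tilde O(n)$ | simple graphs |
| Kenneth-Mordoch, Krauthgamer [KK26] | $\tilde O(n^{12/13})$ | simple graphs |
| [KK26] | $\tilde O(n/\Delta)$ | simple, minimum degree $\ge\Delta$ |
| [KK26] | $\tilde O(n^{3/2})$ | none |

For general $\lambda$, subpolynomial update time was known only for a $(1+o(1))$-approximation [EHL25]. We achieve it for the exact problem.

**Theorem 1.** Let $G$ be an unweighted $n$-vertex multigraph that starts with $m_0$ edges, undergoes insertions and deletions of single edges, and always has at most $n^{O(1)}$ edges. There is a randomized algorithm that reports $\lambda(G)$ after every update and spends total time
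$$(n+m_0+t)\cdot 2^{O(\log^{3/4}n)}$$
on the first $t$ updates. When $G$ is connected, it also maintains a minimum cut. It reports the side of a given vertex in $2^{O(\log^{3/4}n)}$ time and lists the cut edges in $\lambda(G)\cdot2^{O(\log^{3/4}n)}$ time. These guarantees hold with high probability over polynomially many operations, even against an adversary who sees all answers.

**Corollary 2.** For every $k$, the maximal $k$-edge-connected subgraphs of an unweighted multigraph with $m\le n^{O(1)}$ edges can be computed with high probability in $(m+n)\cdot2^{O(\log^{3/4}n)}$ time.

For this problem, almost-linear time was known for subpolynomial values of $k$ (see [SY23]). For general $k$ the known bounds were $\tilde O(m\min\{m^{3/4},n^{4/5}\})$, which allows weights [NS23], and $\tilde O(m+n^2/k)$ for simple graphs [HKMR25].

Our update time is amortized, whereas the bounds of [KK26] in the table are worst-case. Theorem 1 cannot extend to arbitrary edge weights unless the OMv conjecture fails (Section 8).

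### Approach and credit

Our approach shares an idea with the cactus algorithm of He, Huang and Saranurak [HHS24], which builds on [Kar00, KP09, Gab16]. Minimum cuts need not be listed. Uncrossing organizes them into a hierarchy of chains and makes the minimal ones unique, and the values of nested cuts can be handled by range additions and range minima.

One update can change the cactus completely. We prove chain and uniqueness properties that tolerate 10% slack, and apply them to a random sample $H$ of $G$.

- Inside a well-connected piece of $H$ with small boundary, the near-minimum cuts fall into few *types*.
- The cuts of a type either form a chain or extend to the enclosing piece in at most one way (Section 4).
- The exact values in $G$ then form Monge matrices indexed by two chains, whose minima we maintain (Section 3).
- A slowly changing family of such pieces covers all near-minimum cuts (Sections 5 and 6).

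A change to $H$ costs $\lambda n^{o(1)}$ amortized time, but only about a $(\log n)/\lambda$ fraction of the updates change $H$.

Several other ingredients have precedents:

- the Monge structure of cuts [MN20, GMW21];
- the locality of small cuts in an expander hierarchy [Li21];
- randomized local cut search [NS23];
- splitting clusters along very small cuts, and buffering updates per scale [EHL25, EHL26];
- XOR sketches of boundaries [AGM12, KKM13];
- reporting a canonical cut [Ken26].

## 2. Preliminaries

Let $V=\{1,\dots,n\}$. We write $\hat O(x)$ for $x\cdot 2^{O(\log^{3/4}n)}$, and $[\cdot]$ for an indicator. "W.h.p." means with probability $1-n^{-a}$ for any desired constant $a$.

For a multigraph $J$, let $\partial_JA$ be the set of edges with exactly one end in $A$, and let $\delta_J(A)=|\partial_JA|$. A *cut* is a nonempty proper subset of $V$. A set $S$ *splits* $M$ if $M\cap S$ and $M\setminus S$ are both nonempty. We use the uncrossing inequality
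$$\delta(A\setminus A')+\delta(A'\setminus A)\le\delta(A)+\delta(A').\tag{1}$$

The *key* of a cut $S$ is $(\delta_G(S),|S|,\min S)$, and keys are ordered lexicographically. The cut $S^*$ of least key is unique. Indeed, two distinct such cuts would intersect and be incomparable, so by (1) their differences would be minimum cuts with fewer vertices.

We use the following known results.

**(T1) Sampling [Kar99].** Suppose $\lambda(G)\ge k$, and $H$ keeps each edge independently with probability $p=\min\{1,C\ln n/k\}$ for a large constant $C$. Then w.h.p. $0.99p\,\delta_G(S)\le\delta_H(S)\le1.01p\,\delta_G(S)$ for all $S$.

**(T2) Dynamic tree sparsifier [GRST21, Theorem 1.1 and §2.1].** Let $J$ be an unweighted $n'$-vertex graph undergoing edge insertions and deletions. In $2^{O(\log^{3/4}n')}$ amortized update time, one can w.h.p. explicitly maintain a rooted edge-weighted tree $\mathcal T$ of depth $O(\log^{1/4}n')$, whose leaves are the vertices of $J$, such that for all $S$
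$$\delta_J(S)\le \operatorname{mincut}_{\mathcal T}(S)\le\gamma\,\delta_J(S),\qquad \gamma=2^{O(\log^{3/4}n')}.$$
Here $\operatorname{mincut}_{\mathcal T}(S)$ is the least weight of a set of tree edges separating $S$ from the other leaves. Since the tree is explicit, the time bound also bounds the number of changes to it. (If $J$ is disconnected, we join the roots under a new root by edges of weight zero.)

**(T3) [HLT01].** Connectivity can be maintained deterministically in polylogarithmic amortized time.

**(T4) (Nash-Williams, Tutte).** A $2t$-edge-connected multigraph has $t$ edge-disjoint spanning trees.

An *array* always means a persistent balanced tree. It supports copying, concatenation, extracting a range, adding a number to a range, and finding the leftmost minimum of a range, each in $O(\log n)$ time.

### Reduction to one scale

**Proposition 3.** Fix an integer $k\ge1$ and $n\le N\le n^{O(1)}$. Let $G$ start empty and undergo at most $N$ updates and $N$ queries, chosen independently of the algorithm's randomness. Suppose $\lambda(G)\ge k$ at every query. There is an algorithm that w.h.p. takes total time $\hat O(N)$ and has the following guarantee. Each query returns either nothing or a cut with its true value. If $\lambda(G)\le1.05k$, it returns $S^*$, with the access described in Theorem 1.

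*Proof of Theorem 1.* Work in epochs. An epoch that starts with $m$ edges inserts them into fresh structures and then handles $n+m$ updates, so $N=2(n+m)$ suffices.

Run Proposition 3 for the $O(\log n)$ scales $k_1=1$, $k_{i+1}=\lfloor1.05k_i\rfloor+1$. After an update, report $0$ if $G$ is disconnected (T3). Otherwise query the scales in increasing order until scale $k_i$ returns a value at most $1.05k_i$. That cut is $S^*$. If scale $k_i$ returns no such value, then $\lambda(G)\ge k_{i+1}$, so the next query is legal.

Correct answers depend only on the current graph, provided we list edges in sorted order. Fix the adversary's coins, and consider the sequence it produces when it receives correct answers. This sequence, and the times at which each scale is queried, do not depend on our coins. W.h.p. we answer it correctly, and then it is the sequence that actually occurs. ∎

Sections 3–7 prove Proposition 3. Updates are buffered and processed at the next query. If there is any query at all, then $nk\le2N$.

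Toss the sampling coins for all $N$ possible insertions in advance, with $p$ as in (T1). Let $H$ consist of the sampled edges currently present. W.h.p. $O(pN)$ insertions are sampled. Also $1/p\le k$, and hence $n\le 2pN$. Put
$$c=0.99pk=O(\log n),\qquad \theta=0.45c,\qquad\beta=1.1c.$$
Call a cut $S$ *near-minimum* if $\delta_H(S)\le\beta$. By (T1), w.h.p. at every query
$$\lambda(H)\ge c\qquad\text{and}\qquad \delta_G(S)\le 2\delta_H(S)/p\ \text{ for all }S.\tag{2}$$
Moreover, $S^*$ is near-minimum whenever $\lambda(G)\le1.05k$, since $1.01\cdot1.05<1.1\cdot0.99$.

## 3. The minimum of a changing Monge matrix

Consider a matrix of dimensions at most $n$ of the form
$$f(i,j)=a_i+b_j-|\{(x,y)\in P:\ x\le i,\ y\le j\}|.$$
Here $a,b$ are arrays and $P$ is a multiset of *points* with $x,y\ge2$. For $i\le i'$ and $j\le j'$,
$$f(i,j')+f(i',j)-f(i,j)-f(i',j')=\bigl|P\cap((i,i']\times(j,j'])\bigr|\ge0.\tag{3}$$
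By (3), the lexicographically first minimizer is coordinatewise below all other minimizers. Call it the *least minimizer*.

A *quadrant update* adds $\pm[i\ge x][j\ge y]$ to $f$. If $x=1$ or $y=1$, this is a range addition to $a$ or $b$. Otherwise it inserts or deletes the point $(x,y)$. We require that a deleted point be present.

**Lemma 4.** Starting from given arrays and $P=\emptyset$, one can maintain the minimum of $f$ and its least minimizer through $t\le n^{O(1)}$ quadrant updates in total time $\hat O(t+1)$.

*Proof.* Two operations take $O((|P|+1)\log n)$ time.

- *Restricting* $f$ to a rectangle $[i_1,i_2]\times[j_1,j_2]$. Keep its *interior* points, those in $(i_1,i_2]\times(j_1,j_2]$. Every other point is dropped or absorbed into an array.
- *Finding the least minimizer.* Sweep the rows, subtracting $1$ from a suffix of a copy of $b$ at each point. Between consecutive points, $f$ is a sum of two arrays, so two range minima suffice.

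Let $B=\lceil2^{\sqrt{\log n}}\rceil$ and $w_r=6B^r$. A *level-$r$ structure* handles a matrix with at most $w_r$ initial points through at most $w_r$ updates. It keeps $(a,b,P)$ current. Level $0$ recomputes from scratch. Level $r\ge1$ works in phases of $s=B^{r-1}$ updates.

*Starting a phase.* We have $|P|\le12Bs$. Divide the rows into $O(B)$ intervals $[i_1,i_2]$, each having at most $s$ points with $x\in(i_1,i_2]$. Divide the columns likewise, and compute the minimum of each resulting block. Let $\mu$ be the overall minimum, and *mark* the blocks whose minimum is at most $\mu+s$. An update changes the difference of two entries by at most $1$. Hence all minimizers during the phase lie in marked blocks.

Let $\Omega$ be the set of blocks $(I,J)$ for which there are marked blocks $(I_1,J_1)$ and $(I_2,J_2)$ with
$$I_1\le I\le I_2\quad\text{and}\quad J_2\le J\le J_1.$$
It contains all marked blocks, and it meets each block row and each block column in an interval.

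We claim that every rectangle of blocks $[I,I']\times[J,J']\subseteq\Omega$ has at most $6s$ interior points. Apply the definition of $\Omega$ to the corners $(I,J')$ and $(I',J)$. This gives entries $(i_1,j_1)$ and $(i_2,j_2)$ of value at most $\mu+s$ with
$$i_1\le\max I,\quad j_1\ge\min J',\quad i_2\ge\min I',\quad j_2\le\max J.$$
All but at most $4s$ interior points lie in $(\max I,\min I']\times(\max J,\min J']$. This set is contained in $(i_1,i_2]\times(j_2,j_1]$, which by (3) has at most $2s$ points. The claim follows.

Take a balanced binary tree on the block rows. For a node $\nu$ with row range $R_\nu$, let $C_\nu$ be the interval of block columns $J$ with $R_\nu\times\{J\}\subseteq\Omega$. The set $R_\nu\times(C_\nu\setminus C_{\mathrm{parent}(\nu)})$ is a union of at most two rectangles, where nothing is subtracted at the root. These $O(B)$ rectangles partition $\Omega$, and every row and column meets $O(\log B)$ of them. Build a level-$(r-1)$ structure on each, with an additive offset.

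*An update.* The update is constant on each rectangle that meets neither row $x$ nor column $y$, so there we change only the offset. Pass it to the other $O(\log B)$ structures. Then take the best of the $O(B)$ answers.

*Cost.* The time $I_r$ to start a phase satisfies $I_r\le O(B^2w_r\log n)+O(B)I_{r-1}$. Thus $I_r\le2^{O(r+1)}B^{r+2}\log n$. The amortized update time satisfies
$$U_r\le I_r/B^{r-1}+O(B\log n)+O(\log B)\,U_{r-1}.$$
Thus $U_r\le B^3(\log n)^{O(r+1)}$.

Start at level $0$, and restart at level $r+1$ when the total number of updates reaches $w_r$. Since $r=O(\sqrt{\log n})$, the amortized cost is $2^{O(\sqrt{\log n}\log\log n)}$. ∎

## 4. Modules

Throughout this section, $\lambda(H)\ge c$.

A *module* is a nonempty set $M\subseteq V$ that is either declared an *atom* or comes with a partition into one or more *child* modules, each different from $V$. Its *submodules* are $M$, its children, their children, and so on. A *cut of $M$* is a nonempty proper subset $A\subset M$ that splits no atom. Its *cost* is $\delta_{H[M]}(A)$. Every module must satisfy:

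- **(M1)** Every cut of $M$ has cost at least $\theta$.
- **(M2)** The value $\delta_H(M)$, the number of children and the nesting depth are all $\hat O(1)$.

A cut of $M$ is *cheap* if its cost is at most $\beta$. By (M1), a cut of cost $b$ splits at most $b/\theta$ disjoint submodules. Since $3\theta>\beta$, a cheap cut splits at most two.

The *terminals* of $M$ are its vertices incident with $\partial_HM$. Its *ports* are the terminals of its children. Every child has a terminal, because $H$ is connected.

The *type* of a cheap cut consists of its cost and the set of terminals it contains. Let $\mathcal F(\tau)$ be the family of cuts of $M$ of type $\tau$. We consider only types that occur. A type is *light* if its cost is below $2\theta=0.9c$, and *heavy* otherwise.

The *configuration* of a cheap cut $A$ records, for every child $K$, whether $K\subseteq A$, whether $K\cap A=\emptyset$, or otherwise the type of $A\cap K$. A configuration $\pi$ determines the side of every port, and hence the type of $A$. Let $I_\pi$ be the union of the children that $\pi$ puts inside $A$. The cuts with configuration $\pi$ are exactly the unions of $I_\pi$ with one cut of the prescribed type from each split child.

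**Lemma 5.** A module has $\hat O(1)$ types and configurations. Given the types of its children, they can be listed in $\hat O(1)$ time.

*Proof.* Contract the atoms of $H[M]$ and double every edge. By (M1) and (T4), the result has $\lceil\theta\rceil$ edge-disjoint spanning trees. A cheap cut crosses one of them at most $2\beta/\theta<5$ times.

Fix a set $W\subseteq M$. In each tree, the subtree spanning the atoms that meet $W$ consists of at most $2|W|$ paths, none having such an atom or a branch point in its interior. The set $A\cap W$ is determined by the side of one vertex and by which paths are crossed an odd number of times. So cheap cuts have at most $2\lceil\theta\rceil(2|W|+1)^4$ different intersections with $W$.

Taking $W$ to be the terminals bounds the number of types, independently of the nesting depth. A configuration is determined by the sides of the ports, the at most two split children, and their types. Taking $W$ to be the ports therefore bounds the number of configurations.

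To list the configurations, try each choice of split children and types. Assign the other children to sides one at a time. Keep a partial assignment only if some completion has cost at most $\beta$. This test is a minimum $s$–$t$ cut computation on $\hat O(1)$ edges. Every surviving branch leads to a configuration or to one of the two trivial assignments. ∎

**Lemma 6 (chains).** If $\tau$ is light, then $\mathcal F(\tau)$ is a chain under inclusion. Each configuration of type $\tau$ occupies a consecutive *segment* of this chain, and the segments are ordered by the number of ports their sets contain. Each segment is either $\{I_\pi\}$ or $\{I_\pi\cup A':A'\in\mathcal F(\tau')\}$ for a light type $\tau'$ of one child.

*Proof.* Suppose $A,A'\in\mathcal F(\tau)$ are incomparable. Both differences are nonempty and contain no terminal. Their boundaries in $H[M]$ therefore equal their boundaries in $H$, which have size at least $c$. Now (1) gives $2c<1.8c$, a contradiction.

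A light cut splits at most one child $K$, and the resulting cut of $K$ is light. That cut contains some but not all terminals of $K$. Otherwise it, or its complement in $K$, would have fewer than $c$ boundary edges in $H$.

So the sides of the ports determine the split child and the sides of the other children. Together with the cost of $\tau$, they determine the whole configuration. Finally, the set of ports in a cut only grows along the chain. ∎

**Lemma 7 (unique extension).** A heavy type of a child $K$ occurs in at most one configuration of $M$. That configuration splits no other child.

*Proof.* A second split child would bring the cost to at least $3\theta>\beta$.

Suppose that two configurations $\pi\ne\pi'$ use the type, and take a cut $A'$ of $K$ of this type. Each of $I_\pi\cup A'$ and $I_{\pi'}\cup A'$ cuts at most $\beta-0.9c=0.2c$ edges of $H[M]$ that are not inside $K$. Inside $K$ they cut the same edges. So their symmetric difference $I_\pi\triangle I_{\pi'}$ is a cut of $M$ of cost at most $0.4c<\theta$. This contradicts (M1). ∎

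We say that this configuration *owns* the heavy type.

We now keep track of exact values in $G$. A *cross edge* of $M$ is an edge of $G$ joining two different children. We make three assumptions, which later sections ensure:

- We know $\partial_HK$, $|K|$ and $\min K$ for every submodule $K$.
- We can list the submodules containing a given vertex in $\hat O(1)$ time.
- While the structure for $M$ exists, the edges of $H$ touching $M$ change only inside atoms.

**Lemma 8.** There is a structure $\mathcal D(M)$, empty for atoms, that supports the following operations in the stated amortized times. Here $w$ is the current number of cross edges of $M$.

- *Build* it in $\hat O(1+w)$ time from the list of cross edges and one structure for each child. These structures become part of it.
- *Update* it for the insertion or deletion of an edge of $G[M]$ in $\hat O(1)$ time. Edges inside an atom may be ignored.
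- *Dismantle* it in $\hat O(1+w)$ time, returning up-to-date structures for the children.

If $M=V$, the structure maintains the cut of least key among the near-minimum cuts that split no atom, if there are any. In $\hat O(1)$ time it can test whether a vertex is in this cut, and list the submodules that the cut splits.

*Proof.* A *term* is a function of a set $A$ that is either an integer constant, $\pm[u\in A]$, or $\pm[u\in A][v\in A]$. An edge $uv$ contributes
$$[u\in A]+[v\in A]-2[u\in A][v\in A]$$
to $\delta(A)$. So adding an edge to a function, or removing it, means adding four terms. For every submodule we store its cross edges and the following data.

*Light types.* For a light type of a submodule $K$, with chain $A_1\subset A_2\subset\cdots$, store its segments, their lengths, and the array of values $\delta_{G[K]}(A_i)$. Given $i$, descending through the segments yields $|A_i|$, $\min A_i$ and membership in $A_i$ in $\hat O(1)$ time.

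For a vertex $v$, the number $x-1$ of sets omitting $v$ is a sum over the segments. Each summand is zero, the segment length, or the corresponding number for a child's type. We compute these numbers bottom-up, for all light types of all submodules containing $v$, in $\hat O(1)$ time. Since $[v\in A_i]=[i\ge x]$, adding a term to the array is one range addition.

*Heavy types.* For a heavy type $\tau$ we represent a function $f_\tau$ on $\mathcal F(\tau)$. Each configuration $\pi$ of type $\tau$ has an offset $o_\pi$, and is of one of two kinds.

1. It owns a heavy type $\tau'$. Then $f_\tau(I_\pi\cup A')=o_\pi+f_{\tau'}(A')$.
2. It splits at most two children, with light types whose chains are $(A_i)$ and $(A'_j)$. A missing chain is taken to be $(\emptyset)$. Then $f_\tau(I_\pi\cup A_i\cup A'_j)=o_\pi+f_\pi(i,j)$, where the matrix $f_\pi$ is kept by Lemma 4.

The invariant is:

> If a heavy type $\tau$ of a submodule $K$ has no owner, then $f_\tau=\delta_{G[K]}$.

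To add a term to $f_\tau$, go through its configurations and substitute the sides of the unsplit children. If the result is constant, change the offset. Otherwise, for the first kind, add the result to $f_{\tau'}$ recursively. By Lemma 7, no other configuration depends on $f_{\tau'}$. For the second kind, the result is zero or a quadrant update.

The recursion enters only submodules containing a vertex of the term. By Lemma 7 it enters each of their types at most once. So it takes $\hat O(1)$ amortized time.

On returning from the recursion, each type recomputes the least triple $(f_\tau(A),|A|,\min A)$ and a configuration attaining it. For the first kind, the best set of $\tau'$ gives a best set for $\pi$. For the second kind, the least minimizer does, because its set is contained in that of every other minimizer.

*Build.* List the configurations by Lemma 5. Form each light array by concatenating copies of the children's arrays, with a single $0$ for each segment that splits no child. Start each matrix from copies of its two arrays, with no points. Set all offsets to $0$. Every function of $M$ now equals $\sum_K\delta_{G[K]}(A\cap K)$, summed over the children $K$. Add all cross edges to all functions of $M$.

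*Update.* In each submodule containing both ends of the edge, apply the change to every light array and to every heavy type without an owner. The owned types of these submodules receive the same terms through their owners. Also adjust the relevant list of cross edges.

A point of a matrix arises only from an edge between its two split children. Such an edge is always added before it is removed, as Lemma 4 requires.

*Dismantle.* Remove all cross edges of $M$ from its functions. If $\pi$ owns a type $\tau'$ of a child $K$, we now have $o_\pi+f_{\tau'}=\delta_{G[K]}$. Add the constant $o_\pi$ to $f_{\tau'}$, and discard the data of $M$. This restores the invariant for the children.

Finally, if $M=V$, all types of $M$ have cost at least $c$. They are therefore heavy, and they have no owner. The best of their stored triples is the required key. Following the stored configurations and chain indices gives access to the cut. ∎

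## 5. Clusters

Let $q=\lceil\gamma\beta\rceil=\hat O(1)$, with $\gamma$ from (T2).

**Lemma 9.** In total time $\hat O(N)$ one can w.h.p. maintain, at query times, a rooted tree of vertex sets called *clusters*. The root is $V$ and is permanent. Every other cluster is a cut, and the children of a cluster are disjoint subsets of it. The following hold.

- **(C1)** The depth is at most $D=O(\log n)$, and $\delta_H(X)\le q$ for every cluster $X$.
- **(C2)** For every near-minimum cut $S$ and every cluster $X$, one of $X\cap S$ and $X\setminus S$ is covered by at most $q$ children of $X$.
- **(C3)** From one query to the next, some clusters *die* and some are *born*. There are $\hat O(pN)$ births in total. A surviving non-root cluster keeps its vertex set, its incident edges of $H$, and its tree of descendants, all of which survive.
- **(C4)** The clusters containing a vertex can be listed in $\hat O(1)$ time. The set $\partial_GX$ can be listed in $\hat O(1/p)$ time. The size and least vertex of a cluster minus $\hat O(1)$ disjoint descendants can be found in $\hat O(1)$ time.

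*Proof.* Reserve one new vertex for each sampled insertion, and use it to subdivide that edge. Run (T2) on the resulting simple graph $J$. It has $O(pN)$ vertices and $O(pN)$ updates.

For a node $x$ of $\mathcal T$, let $V_x$ be the set of vertices of $V$ below it. By the first inequality in (T2), the edge above $x$ has weight at least $\delta_H(V_x)$. Call $x$ *proper* if $V_x$ is a cut. The edge above a proper node has weight at least $1$, since $H$ is connected.

The non-root clusters are the proper nodes whose parent edge has weight at most $q$, ordered by ancestry. Different nodes count as different clusters even if their vertex sets agree. This gives (C1).

For (C2), extend $S$ to a cut of $J$ of the same value. By (T2), we can two-colour $\mathcal T$ consistently with this cut so that the bichromatic edges have total weight at most $q$. So at most $q$ proper nodes differ in colour from their parent, and all of them are clusters.

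Let $x$ be the node of $X$. For the root cluster, take the lowest node with $V_x=V$. Every vertex of $X$ whose colour differs from that of $x$ lies below one of those at most $q$ nodes that is strictly below $x$. Each such node lies in one child of $X$. This proves (C2).

For (C3), compare the trees at consecutive queries. Call a node *dirty* if, in either tree, its subtree contains a changed node or an end of an updated edge of $H$. A changed node is one that was created, deleted, given a new parent, or reweighted. Clusters at dirty nodes of the old tree die, and those at dirty nodes of the new tree are born. Every other node has the same subtree in both trees, and that subtree has no dirty node. There are $\hat O(pN)$ dirty nodes in total, including the initial tree.

For (C4), keep a private copy of $\mathcal T$. Each node stores $|V_x|$ and a heap of the least vertices of its children. Temporarily removing descendants then gives the required sizes and minima.

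To list boundaries, hash each edge of $G$ to one of $\lceil4q/p\rceil$ cells in each of $O(\log n)$ independent tables. For each cell, node $x$ stores the XOR of the identifiers of the edges of $\partial_GV_x$ hashed there. A cluster has at most $2q/p$ boundary edges by (2). So w.h.p. each of them is alone in some cell. Read all cells, and keep the values that identify an edge with exactly one end in $X$.

An update of $G$ changes $\hat O(1)$ cells. The tables of a node are the XOR of its children's tables. So the new tables of a dirty node are obtained by XORing out its old dirty children and XORing in its new ones. This costs $\hat O(1/p)$ per dirty node, and $\hat O(N)$ in total. ∎

## 6. Covering all near-minimum cuts

### 6.1 Local search

Let $z=10q^2+1$. A *pocket* is a family $Z$ of at most $z$ disjoint vertex sets with two properties.

1. For every partition of $Z$ into two nonempty subfamilies, at least $\theta$ edges of $H$ join them.
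2. For some $Z_0\subseteq Z$ with $|Z_0|\le3$, at most $\beta$ edges of $H$ go from members of $Z\setminus Z_0$ to vertices outside $\bigcup Z$.

Let $\Gamma$ be a family of disjoint vertex sets, each with $\delta_H\le10q$. View it as a multigraph, whose nodes are these sets and whose edges are the edges of $H$ between them. Assume the edges at a node can be listed in $\hat O(1)$ time.

**Lemma 10.** Given $s\in\Gamma$, in $\hat O(1)$ time one can find a subfamily of $\Gamma$ that w.h.p. includes every pocket $Z$ with $s\in Z\subseteq\Gamma$.

*Proof.* Put $t=\lceil\theta\rceil$ and $R=\lceil\log_{4/3}(2z)\rceil$. One trial runs as follows, with coins tossed only when needed.

Each node is *blocked* with probability $1/z$. In each of $R$ rounds, each edge is *selected* with probability $1/(t+1)$. Consider the graph of unblocked nodes and of edges selected at least once. A *clump* is a component of this graph with at most $z$ nodes.

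Start from $W=\{s\}$ and repeat seven times: add all clumps meeting $W$, then add all neighbours of $W$ in $\Gamma$. Each search for a clump stops after $z+1$ nodes, so the trial takes $\hat O(1)$ time.

Fix a pocket $Z\ni s$. The following three events are independent.

- The blocked members of $Z$ are exactly $Z_0$. This has probability at least $z^{-3}/4$.
- None of the edges in property 2 is selected. Since $\beta\le3t$, this has probability at least $e^{-3R}$.
- The selected edges inside $Z$ connect $Z$. While there are $\kappa\ge2$ components, each selects an edge to another with probability at least $1/2$ in the next round. So each round multiplies the expectation of $\kappa-1$ by at most $3/4$. The event has probability at least $1/2$.

All three hold with probability $z^{-O(1)}$. In that case every member of $Z$ is reached from $s$ by a simple path of selected edges inside $Z$. This path consists of at most three blocked nodes and at most four subpaths that each lie in a clump. Hence $Z\subseteq W$.

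Output the union of $z^{O(1)}\log n$ trials. For each of the at most $n$ nodes that share a pocket with $s$, fix one such pocket, and take a union bound. ∎

### 6.2 The modules of a cluster

When a non-root cluster is born, we partition it into modules, which stay fixed for its lifetime. Children are processed before parents.

For any cluster $X$, let $\Gamma_X$ consist of the modules of the children of $X$, together with the set $o_X=V\setminus X$ if $X$ is not the root. For a newborn cluster $X$, proceed as follows.

1. Run Lemma 10 in $\Gamma_X$ from $o_X$. A child of $X$ is *active* if one of its modules is found.
2. Make the *core*, which is $X$ minus its active children, into a single atom if it is nonempty. The core and the modules of the active children are the *parts* of $X$.
3. Contract the parts in $H[X]$. Starting with one group, repeatedly divide a group into two that are joined by fewer than $\theta$ edges, as long as this is possible. Each final group becomes a module of $X$, with its parts as children.

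The *atoms of $X$* are the atoms of these modules.

**Lemma 11.** The modules $M_1,\dots,M_r$ of $X$ satisfy (M1), (M2), and $r\le\sum_i\delta_H(M_i)\le10q$.

*Proof.* A cut of $M_i$ that splits a child has cost at least $\theta$ by induction. Any other cut of $M_i$ has cost at least $\theta$ by step 3.

Let $\Sigma=\sum_i\delta_H(M_i)$. We have $\Sigma\ge\lceil c\rceil r$, so
$$\Sigma\le q+2\theta(r-1)\le q+0.9\,\Sigma.$$
There are $\hat O(1)$ active children. Hence the number of parts and the $H$-boundary of the core are $\hat O(1)$. The nesting depth is $O(D)$. ∎

We store $\partial_GM$ and $\partial_HM$ for each module of each cluster. Every edge that leaves a part of $X$ lies in $\partial_GX$ or in the stored list of a module of an active child. So by (2) and (C4), the construction takes $\hat O(1/p)$ time, including all new boundary lists and lists of cross edges.

To find the modules containing a vertex, go through its clusters from the bottom up. In each cluster, the vertex lies either in an already identified module of an active child or in the core. This takes $\hat O(1)$ time, and it provides the access needed by Lemmas 8 and 10.

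### 6.3 Windows

Each non-root cluster $Y$ has a list $L(Y)$ of disjoint clusters that includes $Y$. Its *window* is a module with vertex set $V$. The children of the window are the modules of the clusters in $L(Y)$, and one atom containing all remaining vertices, if there are any. It satisfies (M1) because $\lambda(H)\ge c$.

To *refresh* $Y$, first remove it from all other lists. Then run Lemma 10 from every module of $Y$ in $\Gamma_X$, where $X$ is the parent of $Y$. Let $L(Y)$ be the set of children of $X$ that have a module found by these searches. Fix an upper bound $\ell=\hat O(1)$ on the size of such a list. This bound gives (M2) for windows.

At each query, dead clusters are removed from all lists, and their own lists are discarded. After the modules of all newborn clusters have been built, we apply three rules.

- **(R1)** Refresh every newborn cluster.
- **(R2)** For each cluster $X$ that has just died, refresh every non-root cluster that contains an end of an edge of its former boundary $\partial_HX$.
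- **(R3)** While some cluster is in more than $2\ell$ lists, refresh it.

Rules (R1) and (R2) cause $\hat O(pN)$ refreshes in total. Each raises $\sum_Y|L(Y)|$ by at most $\ell$. Each refresh under (R3) lowers this sum by at least $\ell$. So there are $\hat O(pN)$ refreshes and list changes in total.

From now on, assume that all calls to Lemma 10 succeed. This holds w.h.p., since each call uses fresh coins.

**Lemma 12.** After the refreshes of a query, let $Z$ be a nonempty pocket consisting of modules of children of a cluster $X$. Let $\mathcal U$ be the set of these children. Then some list contains $\mathcal U$.

*Proof.* Let $Y$ be the most recently refreshed member of $\mathcal U$. By (R1), all members of $\mathcal U$ existed at that refresh. By (C3), $Z$ was then a pocket.

We claim that the members of $\mathcal U$ were also siblings then. Suppose not. Since $Z$ is connected, some edge $e$ of $H$ joins two members $Y_1,Y_2$ that had different parents. One of these parents, say the parent $X_1$ of $Y_1$, was disjoint from the other member. So $e\in\partial_HX_1$.

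If $X_1$ had survived until now, it would still be the parent of $Y_1$. It would then equal $X$ and contain $Y_2$, which is impossible. So $X_1$ died at a later query, and (R2) refreshed $Y_1$. This contradicts the choice of $Y$.

The refresh of $Y$ therefore put all of $\mathcal U$ into $L(Y)$. No member has been refreshed or has died since, so none has been removed. ∎

**Lemma 13 (coverage).** At every query, each near-minimum cut $S$ splits no atom of some window.

*Proof.* Let $X$ be a lowest non-root cluster that has an atom split by $S$. If there is none, let $X$ be the root. In both cases, $S$ splits no atom of any child of $X$.

The statement is symmetric under complementing $S$. So by (C2) we may assume that at most $q$ children of $X$ cover $S\cap X$.

Let $Z$ be the family of members of $\Gamma_X$ that meet $S$. It covers $S$, and $|Z|\le z$ by Lemma 11. We check that it is a pocket.

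1. If $S$ is partitioned into nonempty sets $A,A'$, then the number of edges of $H$ between them is
$$\tfrac12\bigl(\delta_H(A)+\delta_H(A')-\delta_H(S)\bigr)\ge\tfrac12(2c-\beta)=\theta.$$
2. By (M1), $S$ splits at most two modules in $Z$. Let $Z_0$ consist of these, together with $o_X$ if $o_X\in Z$. All other members of $Z$ lie inside $S$. Their edges to vertices outside $\bigcup Z$ therefore belong to $\partial_HS$.

Suppose $o_X\in Z$, so that $X$ is not the root. The two pocket properties involve only edges touching $X$. By (C3), $Z$ was already a pocket when $X$ was born. Hence every child that meets $S$ is active, and the core of $X$ is disjoint from $S$. Then $S$ splits no atom of $X$, a contradiction.

So $Z$ consists of modules of children of $X$. By Lemma 12, some list contains all children of $X$ that meet $S$. These children cover $S$, and $S$ splits none of their atoms. All other atoms of that window are disjoint from $S$. ∎

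## 7. Proof of Proposition 3

A structure $\mathcal D(M)$ can be part of only one larger structure, so we keep several copies of it. The *rank* of a cluster is $0$ if it has no active child. Otherwise it is one more than the largest rank of an active child.

A cluster of rank $\rho\le D$ keeps $2\ell(D+1-\rho)$ copies of $\mathcal D(M)$ for each of its modules. Its parent uses at most $2\ell(D-\rho)$ of them. By (R3), the remaining $2\ell$ suffice for the windows. Each window has one structure, and a heap holds the best key of each window.

At a query, perform the following steps.

1. Feed the buffered updates of $H$ to (T2) to learn which clusters die. Still using the old private tree and the old graph, dismantle the windows whose lists contain a dying cluster. Then dismantle the structures of the dying clusters, parents first.
2. Bring the private tree and its tables up to date. Apply each buffered update of $G$ to the surviving boundary lists and structures.
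3. Build the modules and structures of the newborn clusters, children first.
4. Apply (R1)–(R3). Dismantle the remaining windows whose lists changed. Then build all missing windows.
5. Return the best cut in the heap, if there is one.

**Correctness.** By Lemma 8, every key in the heap is the true key of a cut. If $\lambda(G)\le1.05k$, then $S^*$ is near-minimum. By Lemma 13 it is a candidate in some window, so it is returned.

**Cost of updates.** In step 2, an update to an edge $uv$ is applied in three places:

- the boundary lists of modules containing exactly one of $u,v$;
- the copies, not currently part of a larger structure, for modules of clusters that contain both;
- the windows whose lists have a cluster containing $u$ or $v$.

In every other window, the edge lies inside the atom of remaining vertices. A vertex is in at most $D$ non-root clusters, and each cluster is in at most $2\ell$ lists. So an update causes $\hat O(1)$ operations, each of amortized cost $\hat O(1)$.

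**Cost of rebuilding.** By (C3) and the bound on list changes, $\hat O(pN)$ structures are built or dismantled in total. Each such operation uses the graph as it was at some query. By (M2) and (2), the module then has $\hat O(1/p)$ cross edges. The total cost is $\hat O(pN)\cdot\hat O(1/p)=\hat O(N)$. The same bound covers the construction of modules and the refreshes.

**Reporting the cut.** Lemma 8 gives membership tests. Each edge of the returned cut is a cross edge of one of the $\hat O(1)$ submodules that the cut splits. Testing all their cross edges takes $\hat O(1/p)$ time, and $1/p\le k\le\lambda(G)$.

This proves Proposition 3, and with it Theorem 1. ∎

## 8. An application and a limit

*Proof of Corollary 2.* We use the reconnection idea of [GIKP22].

Repeatedly remove vertices of degree less than $k$. Each is a singleton in the answer. The number $n'$ of remaining vertices satisfies $n'k\le2m$. If $n'\le n^{1/5}$, merge parallel edges and finish by recursive minimum cuts in $O(n'^4)$ time.

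Otherwise use Theorem 1. A *link* is a bundle of $k$ new parallel edges. Join the connected components into a tree by links. While the minimum cut has fewer than $k$ edges, delete its edges and insert a link between the ends of one of them.

Such a cut crosses no link, and both of its sides are connected. So the graph stays connected. The new link is a bridge when viewed as a single edge. Old links remain bridges, because the new link replaces an edge with the same ends. Hence fewer than $n'$ links are ever inserted. The numbers of updates and of reported edges are both $O(m+n'k)=O(m)$.

No edge of a $k$-edge-connected subgraph of the input is ever deleted. At the end the whole graph is $k$-edge-connected. Since the links are bridges, each component left after removing them is also $k$-edge-connected. These components are therefore the maximal $k$-edge-connected subgraphs. ∎

**Arbitrary weights.** Encode an $n\times n$ Boolean matrix as a bipartite graph with unit weights, and add two vertices $s,t$. Given a set $U$ of rows and a set $W$ of columns, attach $U\cup W$ to $s$ and all other rows and columns to $t$, using edges of weight $n^2+1$. This takes $O(n)$ weighted updates.

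The minimum cut now has value $\sum_{v\in U\cup W}\deg(v)-2e(U,W)$, where degrees refer to the bipartite graph and $e(U,W)$ counts the edges between $U$ and $W$. It thus reveals whether the submatrix $U\times W$ contains a one. So exact weighted minimum cut with polynomial preprocessing and $O(n^{1-\epsilon})$ amortized time per operation would solve the OuMv problem in truly subcubic time, refuting the OMv conjecture [HKNS15].

For unweighted graphs, it remains open whether subpolynomial update time for all $\lambda$ can be achieved deterministically or in the worst case.

## References

- [AGM12] K. J. Ahn, S. Guha, A. McGregor. Analyzing graph structure via linear measurements. SODA 2012.
- [dVC25] T. de Vos, A. Christiansen. Tree-packing revisited: faster fully dynamic min-cut and arboricity. SODA 2025.
- [EHL25] A. El-Hayek, M. Henzinger, J. Li. Fully dynamic approximate minimum cut in subpolynomial time per operation. SODA 2025. arXiv:2412.15069.
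- [EHL26] A. El-Hayek, M. Henzinger, J. Li. Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time. SODA 2026. arXiv:2512.13105.
- [Gab16] H. Gabow. The minset-poset approach to representations of graph connectivity. ACM Trans. Algorithms, 2016.
- [GHN+23] G. Goranci, M. Henzinger, D. Nanongkai, T. Saranurak, M. Thorup, C. Wulff-Nilsen. Fully dynamic exact edge connectivity in sublinear time. SODA 2023.
- [GIKP22] L. Georgiadis, G. Italiano, E. Kosinas, D. Pattanayak. On maximal $k$-edge-connected subgraphs of undirected graphs. arXiv:2211.06521.
- [GMW21] P. Gawrychowski, S. Mozes, O. Weimann. A note on a recent algorithm for minimum cut. SOSA 2021.
- [GRST21] G. Goranci, H. Räcke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021. arXiv:2005.02369.
- [HHS24] Z. He, S.-E. Huang, T. Saranurak. Cactus representation of minimum cuts: derandomize and speed up. SODA 2024. arXiv:2401.10856.
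- [HKMR25] M. Henzinger, E. Kosinas, R. Münk, H. Räcke. Efficient contractions of dynamic graphs – with applications. arXiv:2509.05157.
- [HKNS15] M. Henzinger, S. Krinninger, D. Nanongkai, T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
- [HLT01] J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. J. ACM, 2001.
- [JST24] W. Jin, X. Sun, M. Thorup. Fully dynamic min-cut of superconstant size in subpolynomial time. SODA 2024. arXiv:2401.09700.
- [Kar99] D. Karger. Random sampling in cut, flow, and network design problems. Math. Oper. Res., 1999.
- [Kar00] D. Karger. Minimum cuts in near-linear time. J. ACM, 2000.
- [Ken26] Y. Kenneth-Mordoch. Faster pseudo-deterministic minimum cut. arXiv:2602.14550.
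- [KK26] Y. Kenneth-Mordoch, R. Krauthgamer. Fully dynamic edge connectivity in $\tilde O(n^{12/13})$ time. arXiv:2607.10689.
- [KKM13] B. Kapron, V. King, B. Mountjoy. Dynamic graph connectivity in polylogarithmic worst case time. SODA 2013.
- [KP09] D. Karger, D. Panigrahi. A near-linear time algorithm for constructing a cactus representation of minimum cuts. SODA 2009.
- [Li21] J. Li. Deterministic mincut in almost-linear time. STOC 2021.
- [MN20] S. Mukhopadhyay, D. Nanongkai. Weighted min-cut: sequential, cut-query, and streaming algorithms. STOC 2020.
- [NS23] C. Nalam, T. Saranurak. Maximal $k$-edge-connected subgraphs in weighted graphs via local random contraction. SODA 2023. arXiv:2302.02290.
- [SY23] T. Saranurak, W. Yuan. Maximal $k$-edge-connected subgraphs in almost-linear time for small $k$. arXiv:2307.00147.
- [Tho07] M. Thorup. Fully-dynamic min-cut. Combinatorica, 2007.
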